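# Linear recurrences and quasi-polynomial formulas for all affine Kazhdan–Lusztig polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goodman and Wenzl compute affine Kazhdan–Lusztig elements along a path, correcting each step by recursively computed lower elements. We show that the corrections can be eliminated. For every affine Weyl group, the whole Kazhdan–Lusztig basis is generated from finitely many elements by one linear recurrence with constant central coefficients. The coefficients of the Kazhdan–Lusztig polynomials, of their antispherical and inverse versions, and of the structure constants are piecewise quasi-polynomial in all their arguments. For a fixed root system, each coefficient can therefore be computed in a bounded number of arithmetic operations.

## 1. Introduction

### 1.1. Notation

Let $G$ be a simply connected simple complex group. Write $\Phi$ for its root system, $W_f$ for its Weyl group, $Q\subset X$ for its root and weight lattices, and $X_+=\bigoplus_{i=1}^r\mathbb N\varpi_i\cong\mathbb N^r$ for its dominant weights. Put
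$$W=W_f\ltimes X\ \supset\ W_{\rm aff}=W_f\ltimes Q .$$
Every irreducible affine Weyl group is such a $W_{\rm aff}$. Translation by $\lambda$ is denoted $t_\lambda$.

We use the normalization of [S1, GW]. The Hecke algebra $\mathcal H$ of $W$ has the standard $\mathbb Z[v^{\pm1}]$-basis $H_x$, with $H_s^2=1+\xi H_s$ and $\xi=v^{-1}-v$. Its Kazhdan–Lusztig basis is $C_x$, with $C_s=H_s+v$. Write
$$C_x=\sum_y h_{y,x}H_y,\qquad H_x=\sum_y g_{y,x}C_y,\qquad C_xC_y=\sum_z h_{x,y,z}C_z .$$
Both $h_{y,x}$ and $g_{y,x}$ lie in $\delta_{y,x}+v\mathbb Z[v]$. The Bernstein elements $\theta_\lambda$ are defined by $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$ and $\theta_\lambda=H_{t_\lambda}$ for $\lambda\in X_+$.

Let $W^f\subset W_{\rm aff}$ be the set of minimal representatives of the cosets $W_fx$. These correspond to the dominant alcoves. The antispherical module has bases $N_x=1\otimes H_x$ and $\underline N_x=1\otimes C_x=\sum_y n_{y,x}N_y$, indexed by $W^f$. By [S1, §3], $1\otimes C_x=0$ for $x\in W_{\rm aff}\setminus W^f$, and
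$$n_{y,x}=\sum_{w\in W_f}(-v)^{\ell(w)}h_{wy,x}.\tag{1}$$

At level $l$, translations are multiplied by $l$. For $\mu\in X_+$, let $x(\mu)\in W^f$ label the alcove containing $\mu+\rho+\varepsilon\rho$ for small $\varepsilon>0$. As in [GW], put $n_{\lambda\mu}=n_{x(\lambda),x(\mu)}$ if $\lambda+\rho$ and $\mu+\rho$ lie in one $W_{\rm aff}$-orbit, and $n_{\lambda\mu}=0$ otherwise. In non-simply-laced type, [GW] uses the hyperplanes of the dual root system. Since $\Phi$ is arbitrary, our arguments cover both conventions.

A subset of $\mathbb Z^q$ is *definable* if it is a finite Boolean combination of linear inequalities and congruences with integer coefficients. A function on such a set is *piecewise quasi-polynomial* (PQP) if its domain has a finite partition into definable sets on each of which it is a polynomial over $\mathbb Q$. We regard $W$ as $|W_f|$ copies of $\mathbb Z^r$.

### 1.2. Previous results

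The main theorem of Goodman and Wenzl [GW, §2.3] is the identity
$$\underline N_{\mu+\Lambda}=\mathbf P\,\mathbf F_\Lambda\underline N_\mu$$
for a short dominant step $\Lambda$. The operator $\mathbf F_\Lambda$ is explicit, but $\mathbf P$ subtracts lower basis elements, which must be computed in turn. The number of steps is unbounded as $\mu$ grows. Corrections of this kind are hard to control: Lusztig showed that the $W$-graph of type $\tilde B_2$ is not locally finite [L3].

The strongest non-recursive results I know are the following.

* **The lowest two-sided cell.** The spherical polynomials are $q$-analogues of weight multiplicities, given by a partition function (Lusztig [L1], Kato [K]). Each $C_x$ in the lowest cell is a Weyl character times one of finitely many elements (Xi [X], Blasiak [Bl]).
* **Rank two.** Explicit formulas are due to Libedinsky–Patimo [LP] for $\tilde A_2$ and to Batistelli–Bingham–Plaza [BBP] for $\tilde B_2$.
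* **Special cells at $v=1$.** Bezrukavnikov–Kac–Krylov [BKacK] and Krylov–Suzuki [KS] compute values of parabolic inverse polynomials on the subregular cell. Appendix B of [KS], joint with Bezrukavnikov, proves that such values are quasi-polynomial in one index when the other lies in the cell of a very distinguished nilpotent.
* **Growth.** Coulembier–O'Sullivan–Tubbenhauer [COT] use the lowest cell to show that $\sum_yh_{y,x}(1)$ has order $\ell(x)^{|\Phi^+|}$ along regular rays. Barkley–Gaetz [BG] bound the coefficient of $q$ in $P_{y,x}(q)$.

### 1.3. New results

The following results have no restriction on the rank, the cell, or the distance from the walls.

**Theorem A.** *There are an integer $m\ge1$, divisible by $|X/Q|$, and a finite $W_f$-stable multiset $\Sigma\subset Q$, both depending only on $\Phi$, with the following property. Define central elements $z_k$ by*
$$\prod_{\nu\in\Sigma}(T-\theta_\nu)=T^d-z_1T^{d-1}-\dots-z_d .$$
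*Then for all $w,w'\in W_f$, $\lambda\in X_+$ and $\Lambda\in\{m\varpi_1,\dots,m\varpi_r\}$,*
$$C_{w\,t_{\lambda+(d+1)\Lambda}\,w'}=\sum_{k=1}^d z_k\,C_{w\,t_{\lambda+(d+1-k)\Lambda}\,w'} .$$
*In particular, at every level $l$ and for every dominant alcove $A$,*
$$\underline N_{A+(d+1)l\Lambda}=\sum_{k=1}^d\underline N_{A+(d+1-k)l\Lambda}\,z_k .$$

Every element of $W$ has the form $wt_\lambda w'$ with $\lambda\in X_+$. So the operator $\mathbf P$ is needed only for finitely many initial elements.

**Theorem B.** *The coefficients*
$$[v^k]h_{y,x},\qquad [v^k]n_{y,x},\qquad [v^k]g_{y,x},\qquad [v^k]h_{x,y,z}$$
*are PQP functions of $k$ and the group elements jointly. The values of these polynomials at $v=1$ are also PQP.*

**Corollary C.** *Fix $\Phi$.*

1. *Given $(l,\lambda,\mu,k)$, the integers $[v^k]n_{\lambda\mu}$ and $n_{\lambda\mu}(1)$ can be computed in a bounded number of arithmetic operations, and in time polynomial in the binary length of the input. The formula used is effectively computable from $\Phi$.*
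2. *There are constants $c,D$ such that $\sum_yh_{y,x}(1)\le c(1+\ell(x))^D$ for all $x\in W$.*
3. *Fix a level $l$ at which Soergel's formula $\operatorname{ch}\mathsf T(\mu)=\sum_\lambda n_{\lambda\mu}(1)\operatorname{ch}\Delta(\lambda)$ for quantum tilting modules holds [S1, S2]. Then $\dim\mathsf T(\mu)$ is PQP in $\mu$. The multiplicity of $\mathsf T(\nu)$ as a summand of $\mathsf T(\lambda)\otimes\mathsf T(\mu)$ is PQP in $(\lambda,\mu,\nu)$.*

Part 3 covers arbitrary tensor products, whereas [GW, §3.5] treats a minuscule factor. I do not estimate $m$, $d$, $D$ or the cost of the one-time precomputation, and the formulas are not subtraction-free.

The main idea is that, in Lusztig's asymptotic ring, all corrections with a given value of the $a$-function amount to one division with remainder. This operation preserves linear recurrences (§4). Tracking the absolute values of the characteristic roots then shows that the nonzero roots are roots of monomials (§5).

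## 2. Results used

### 2.1. The Bernstein presentation

See [O, §1.6]. The $\theta_\lambda$ span a subalgebra $\Theta\cong\mathbb Z[v^{\pm1}][X]$, and $\mathcal H=\bigoplus_{w\in W_f}\Theta H_w$. We call the coefficients in this decomposition *Bernstein coordinates*. For a simple root $\alpha$ and $s=s_\alpha$,
$$H_s\theta_\lambda=\theta_{s\lambda}H_s+\xi\,\frac{\theta_\lambda-\theta_{s\lambda}}{1-\theta_{-\alpha}}.\tag{2}$$
The centre is $Z=\Theta^{W_f}$. It is a finitely generated ring, and $\mathcal H$ is a finite $Z$-module.

For $\lambda\in X_+$ put $I(\lambda)=\{i:\langle\lambda,\alpha_i^\vee\rangle=0\}$, and let $\ell_0=|\Phi^+|$. Then
$$H_{wt_\lambda w'}=A\,\theta_\lambda\,B,\tag{3}$$
where $A$ and $B$ are products of at most $\ell_0$ factors $H_s^{\pm1}$ with $s\in W_f$, and depend only on $w,w',I(\lambda)$. To see this, multiply $t_\lambda$ by one finite simple reflection at a time. Whether the length rises or falls depends only on the Weyl chamber containing the alcove of the current element, or of its inverse. That chamber depends on $\lambda$ only through $I(\lambda)$.

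Let $\tau(h)$ be the coefficient of $H_1$ in $h$. It is a trace, and $\tau(H_xH_y)=\delta_{xy,1}$. Opdam's formula [O, Theorem 1.14] states that, as power series in the $\theta_{\alpha_i}$,
$$\sum_{\lambda\in X}\tau(\theta_{-\lambda})\,\theta_\lambda=\prod_{\alpha>0}\frac{(1-\theta_\alpha)^2}{(1-v^2\theta_\alpha)(1-v^{-2}\theta_\alpha)}.\tag{4}$$

### 2.2. The asymptotic ring

We use three facts from Lusztig's papers [L2]. See also the account in [BKarK, §§1–2].

**(J1)** [L2, I–III] There is a function $a:W\to\{0,\dots,\ell_0\}$ such that the span $\mathcal H_{\ge b}$ of the $C_x$ with $a(x)\ge b$ is a two-sided ideal for each $b$. The polynomial $h_{x,y,z}$ is invariant under $v\mapsto v^{-1}$ and has degree at most $a(z)$. The rule
$$j_xj_y=\sum_z\big([v^{a(z)}]h_{x,y,z}\big)\,j_z$$
makes $J=\bigoplus_x\mathbb Zj_x$ an associative ring. It is the direct product of the rings $J_b=\bigoplus_{a(x)=b}\mathbb Zj_x$. The unit of $J_b$ is a finite sum $1_b=\sum_{x\in\mathcal D_b}j_x$.

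Put $\mathcal H_b=\mathcal H_{\ge b}/\mathcal H_{>b}$. Define $\iota_b:\mathcal H_b\xrightarrow{\sim}J_b[v^{\pm1}]$ by $C_x\mapsto j_x$. Transport the $\mathcal H$-bimodule structure along $\iota_b$, and denote it by $*$.

**(J2)** [L2, II, 2.4] For $h\in\mathcal H$ and $j,j'\in J_b[v^{\pm1}]$, we have $(h*j)j'=h*(jj')$ and $j(j'*h)=(jj')*h$.

Consequently $\phi_b(h)=h*1_b$ defines a ring homomorphism $\mathcal H\to J_b[v^{\pm1}]$. It kills $\mathcal H_{>b}$ and satisfies $h*j=\phi_b(h)j$.

Let $R=\prod_bR_b$ be the centre of $J$. For $z\in Z$ we have $z*j=j*z$, so $\phi_b(z)\in R_b[v^{\pm1}]$. We let $Z$ act on all $R[v^{\pm1}]$-modules through $\phi=(\phi_b)_b$; then $\iota_b$ is $Z$-linear. It follows that $J[v^{\pm1}]$ and $R[v^{\pm1}]$ are finite over $Z$. Setting $v=1$ shows that $R$ is a finitely generated ring and that $J$ is a finite $R$-module.

A *point* of a commutative ring is a homomorphism to $\mathbb C$. We often use the fact that points extend along integral extensions. The points of $Z$ are the pairs $(\eta,v_0)$, where $\eta$ is a semisimple conjugacy class of $G$ and $v_0\in\mathbb C^\times$.

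**(J3)** [L2, IV, Theorems 4.2 and 4.8] For each point $\chi$ of $R_b$ there are a homomorphism $\varphi:SL_2\to G$ and a semisimple $\sigma\in G$ centralizing its image, with the following properties. Put $e=d\varphi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\gamma(v)=\varphi(\operatorname{diag}(v,v^{-1}))$. Then
$$b=\ell_0-\tfrac12\dim(G\cdot e),$$
and for every $v_0$ the point $(\chi,v_0)$ of $R_b[v^{\pm1}]$ restricts to the point $(\sigma\gamma(v_0),v_0)$ of $Z$.

Lusztig states this in terms of modules. A simple $J_b\otimes\mathbb C$-module pulls back, for generic $v$, to a standard module with central character $\sigma\gamma(v)$, and $b$ is the dimension of the Springer fibre of $e$. Every $\chi$ occurs on a simple module, because $J_b$ is finite and faithful over $R_b$. Replacing $v$ by $\pm v^{\pm1}$, as other conventions do, does not affect (J3).

### 2.3. Kronecker's theorem in several variables

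**(K)** [Bo] Let $p$ be a nonzero Laurent polynomial over $\mathbb Z$ such that $\log|p|$ has mean zero on the compact torus. Then $p$ is $\pm$ a monomial times a product of cyclotomic polynomials evaluated at Laurent monomials.

### 2.4. Presburger arithmetic

We use the following standard facts [GS, Wo]. Definable sets are closed under projection. Each is a finite union of sets $a+\mathbb Nb_1+\dots+\mathbb Nb_k$. A map with definable graph is affine on each piece of a finite definable partition. Hence PQP functions are closed under sums, products and substitution of definable maps.

**(S)** If $F(p,q)$ is PQP on a definable set whose fibres over $p$ are finite, then $\sum_qF(p,q)$ is PQP in $p$.

All these operations are effective. For (S), one sums over one variable at a time. On suitable definable pieces that variable runs through an arithmetic progression with affine endpoints, and Bernoulli polynomials give the sum.

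Multiplication, inversion and length on $W$ are definable, and $1+\ell(t_\lambda w)$ is comparable with $1+|\lambda|$. For length, this follows from the usual formula [O, (1.1)].

## 3. Tame families

Our finitely generated commutative rings come with a set of points called *unitary*.

* A point $(\eta,v_0)$ of $Z$ is unitary if $|v_0|=1$ and $\eta$ is compact, meaning that its elements lie in compact subgroups.
* A point $\chi$ of $R$ is unitary if $\sigma$ in (J3) is compact. Taking $v_0=1$ shows that $\chi$ determines the class of $\sigma$.
* A point of $S[u^{\pm1}]$ is unitary if its restriction to $S$ is unitary and $u$ is sent to the unit circle. The unique point of $\mathbb Z$ is unitary. This rule covers $R[v^{\pm1}]$ and $\Theta$.

Let $M$ be a module over such a ring $S$. A *family* in $M$ is a map $f:\mathbb N^q\to M$. The shift operators $(T_if)(\mathbf n)=f(\mathbf n+\mathbf e_i)$ act on families. Put
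$$S\langle f\rangle=S[T_1,\dots,T_q]/\operatorname{Ann}(f).$$

Call $f$ *recurrent* if $S\langle f\rangle$ is finite over $S$. Equivalently, for each $i$ some monic polynomial in $S[T_i]$ kills $f$. In that case all families in $S[T_1,\dots,T_q]f$ are determined by their values on one finite box.

Call $f$ *tame over $S$* if it is recurrent and $|\omega(T_i)|\le1$ for every $i$ and every point $\omega$ of $S\langle f\rangle$ that is unitary on $S$.

**Lemma 1.**

(a) *$S$-linear maps preserve tameness, and injective ones also reflect it. If $f$ and $f'$ are tame families on $\mathbb N^q$, so is $(f,f')$. Hence sums of tame families are tame.*

(b) *Let $S\to S'$ be a homomorphism under which unitary points restrict to unitary points. A family in an $S'$-module that is tame over $S$ is tame over $S'$.*

(c) *Let $S\to S'$ be a homomorphism and $M$ an $S'$-module that is finite over $S$. Suppose that a point of $S'$ killing $\operatorname{Ann}_{S'}M$ is unitary if and only if its restriction to $S$ is. Then a family in $M$ is tame over $S$ if and only if it is tame over $S'$.*

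*Proof.* (a) A linear map can only enlarge the annihilator, and an injective map preserves it. Also $\operatorname{Ann}(f,f')=\operatorname{Ann}f\cap\operatorname{Ann}f'$. So $S\langle(f,f')\rangle$ embeds in $S\langle f\rangle\times S\langle f'\rangle$, and each of its points factors through one of the two factors.

(b) The ring $S'\langle f\rangle$ is a quotient of $S'\otimes_SS\langle f\rangle$.

(c) The ring $S'/\operatorname{Ann}M\subset\operatorname{End}_SM$ is finite over $S$. Hence $S\langle f\rangle\subset S'\langle f\rangle$ is a finite extension. Since $S$ is Noetherian, the two notions of recurrence agree. The points of $S\langle f\rangle$ are exactly the restrictions of points of $S'\langle f\rangle$, and the latter kill $\operatorname{Ann}M$. So the two conditions on points agree. ∎

**Lemma 2.** *For $w,w'\in W_f$, the family $\lambda\mapsto H_{wt_\lambda w'}$ on $X_+$ is tame over $Z$.*

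*Proof.* For $I\subset\{1,\dots,r\}$, put $f_I(\lambda)=\theta_\lambda$ if $I(\lambda)=I$, and $f_I(\lambda)=0$ otherwise. This family is killed by $T_i(T_i-\theta_{\varpi_i})$. It is therefore killed by
$$T_i\prod_{\nu\in W_f\varpi_i}(T_i-\theta_\nu)\in Z[T_i].$$
At a unitary point, the roots of this polynomial have modulus $0$ or $1$. Thus $f_I$ is tame. By (3), our family is $\sum_IA_If_IB_I$ for fixed $A_I,B_I\in\mathcal H$. Apply Lemma 1(a). ∎

**Lemma 3.** *Let $f$ be a family with values in $J[v]$ that is tame over $R[v^{\pm1}]$ as a family in $J[v^{\pm1}]$. Then $f|_{v=0}$ is tame over $R$.*

*Proof.* Put $\mathcal O=R[v]\langle f\rangle\cong R[v][T_1,\dots,T_q]f$. Evaluation on a finite box embeds the $R[v]$-module $\mathcal O$ in a finite sum of copies of $J[v]$. Hence $\mathcal O$ is finite over $R[v]$. The ring $R\langle f|_{v=0}\rangle$ is a quotient of $\mathcal O/v\mathcal O$, so $f|_{v=0}$ is recurrent.

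Let $\omega$ be a point of $\mathcal O$ with $\omega(v)=0$ whose restriction $\chi$ to $R$ is unitary. We must show that $|\omega(T_i)|\le1$.

Choose a minimal prime $\mathfrak q\subset\ker\omega$ of $\mathcal O$. It is the annihilator of an element of $\mathcal O$. Its inverse image in $R[v]$ is therefore an associated prime of $J[v]$, so it equals $\mathfrak p[v]$ for a prime $\mathfrak p$ of $R$ [M, Theorem 23.2].

Let $\tilde R$ be the normalization of $R/\mathfrak p$. Let $\tilde{\mathcal O}$ be the subring of $\operatorname{Frac}(\mathcal O/\mathfrak q)$ generated by $\mathcal O/\mathfrak q$ and $\tilde R$. It is integral over $\mathcal O/\mathfrak q$, and also over the integrally closed polynomial ring $\tilde R[v]$. The minimal polynomial $p(v,T)$ of $T_i$ over $\operatorname{Frac}\tilde R[v]$ thus lies in $\tilde R[v][T]$, and
$$\tilde R[v][T]/(p)\subset\tilde{\mathcal O}$$
is an integral extension.

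Extend $\omega$ to $\tilde{\mathcal O}$. Applying $\omega|_{\tilde R}$ to $p$ gives a polynomial $\bar p\in\mathbb C[v][T]$, monic in $T$, with $\bar p(0,\omega(T_i))=0$.

Suppose $|v_0|=1$ and $\bar p(v_0,\zeta)=0$. Then $(\omega|_{\tilde R},v_0,\zeta)$ is a point of $\tilde R[v][T]/(p)$, and it extends to $\tilde{\mathcal O}$. This gives a point of $\mathcal O[v^{-1}]=R[v^{\pm1}]\langle f\rangle$ over $(\chi,v_0)$ with $T_i\mapsto\zeta$. Tameness gives $|\zeta|\le1$.

The $k$-th power sum of the roots of $\bar p(v,T)$ is a polynomial in $v$. We have just bounded it by $\deg_T\bar p$ on the unit circle. By the maximum principle, the same bound holds at $v=0$, for every $k$. Thus $\sum_\zeta(1-\zeta t)^{-1}$, summed over the roots of $\bar p(0,T)$, has no pole in $|t|<1$. All these roots therefore have modulus at most $1$. ∎

## 4. The Kazhdan–Lusztig basis is tame

### 4.1. Division with remainder

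Fix $b\ge1$. Put $\mathsf C_b=\sum_{x\in\mathcal D_b}C_x$ and
$$D_b=1_b*\mathsf C_b=\iota_b(\mathsf C_b^2).$$
Let $U_b=\bigoplus_{|k|<b}v^kJ_b$. By (J1) and $1_b^2=1_b$,
$$D_b\in(v^b+v^{-b})1_b+U_b.\tag{5}$$
For $h\in\mathcal H_{\ge b}$, (J2) gives
$$\phi_b(h)=\iota_b(h\mathsf C_b)=\iota_b(h)*\mathsf C_b=\iota_b(h)D_b.\tag{6}$$
For any $x$, the element $\phi_b(C_x)=\iota_b(C_x\mathsf C_b)$ has $v$-degrees in $[-b,b]$, and its coefficient at $v^{\pm b}$ is $j_x1_b$. Hence
$$\phi_b(C_x)\in U_b\qquad\text{if }a(x)<b.\tag{7}$$

By (5), right multiplication by $D_b$ is injective. Division with remainder gives a decomposition of $R$-modules
$$J_b[v^{\pm1}]=J_b[v^{\pm1}]D_b\ \oplus\bigoplus_{-b\le k<b}v^kJ_b .$$
So the $R[v^{\pm1}]$-module
$$K_b=J_b[v^{\pm1}]\big/J_b[v^{\pm1}]D_b$$
is finite over $R$. Taking the remainder defines an $R$-linear section $\operatorname{rem}:K_b\to J_b[v^{\pm1}]$.

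By (6), $\phi_b$ induces a $Z$-linear map $\bar\phi_b:\mathcal H/\mathcal H_{\ge b}\to K_b$. Also by (6), the $Z$-linear map
$$\mathcal H/\mathcal H_{>b}\longrightarrow \mathcal H/\mathcal H_{\ge b}\oplus J_b[v^{\pm1}],\qquad h\mapsto(h,\phi_b(h))\tag{8}$$
is injective. Finally, (7) gives the key identity
$$\phi_b(C_x)=\operatorname{rem}\,\bar\phi_b(C_x\bmod\mathcal H_{\ge b})\qquad\text{if }a(x)<b.\tag{9}$$
Together, (8) and (9) determine $C_x$ modulo $\mathcal H_{>b}$ from $C_x$ modulo $\mathcal H_{\ge b}$. They replace the operator $\mathbf P$.

Let $K_b'\subset K_b$ be the $R[v^{\pm1}]$-submodule generated by the image of $\bar\phi_b$.

**Lemma 4.**

(a) *In a finite $R[v^{\pm1}]$-module, tameness over $Z$ and over $R[v^{\pm1}]$ are equivalent.*

(b) *In $K_b'$, tameness over $R[v^{\pm1}]$ and over $R$ are equivalent.*

*Both statements remain true after adjoining a variable $u^{\pm1}$ to all rings and modules.*

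*Proof.* We check the hypotheses of Lemma 1(c), which are preserved by adjoining $u^{\pm1}$. The finiteness hypotheses were established above.

(a) If $|v_0|=1$, then $\gamma(v_0)$ is compact and commutes with $\sigma$. So $\sigma\gamma(v_0)$ is compact if and only if $\sigma$ is.

(b) Let $(\chi,v_0)$ kill $\operatorname{Ann}K_b'$, with $\chi$ unitary. We must show that $|v_0|=1$. The point $\chi$ factors through $R_b$. Let $\sigma,\gamma,e$ be its data from (J3).

The ideal $\prod_{a<b}\operatorname{Ann}_Z\mathcal H_a$ kills $\mathcal H/\mathcal H_{\ge b}$, and hence kills $K_b'$. So for some $a<b$, the restriction of $(\chi,v_0)$ to $Z$ kills
$$\operatorname{Ann}_Z\mathcal H_a=\ker\big(Z\to R_a[v^{\pm1}]\big).$$
This restriction therefore extends to a point $(\chi',v_0)$ of $R_a[v^{\pm1}]$. Let $\sigma',\gamma',e'$ be the data of $\chi'$. After conjugating them, we have
$$\eta:=\sigma\gamma(v_0)=\sigma'\gamma'(v_0),\qquad\text{so}\qquad \operatorname{Ad}(\eta)e'=v_0^2e'.$$

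Let $\mathfrak g=\bigoplus_k\mathfrak g_k$ be the grading of $\operatorname{Lie}G$ defined by $\gamma$. Since $\sigma$ is compact, all eigenvalues of $\operatorname{Ad}\eta$ on $\mathfrak g_k$ have modulus $|v_0|^k$. If $|v_0|\ne1$, it follows that $e'\in\mathfrak g_2$.

By $\mathfrak{sl}_2$-theory, $[\mathfrak g_0,e]=\mathfrak g_2$, so $\mathfrak g_2\subset\overline{G\cdot e}$. Thus $\dim G\cdot e'\le\dim G\cdot e$. By (J3) this means $a\ge b$, a contradiction. ∎

### 4.2. Passing between $J$ and $\mathcal H$

The rule $j_x\mapsto C_x$ defines a $\mathbb Z[u^{\pm1}]$-linear map and a $\mathbb Z[v^{\pm1}]$-linear bijection
$$\psi_u:J[u^{\pm1}]\to\mathcal H[u^{\pm1}],\qquad \psi_v:J[v^{\pm1}]\to\mathcal H .$$
Here $u$ is independent of $v$. The bijection $\psi_v$ is not $Z$-linear, but it preserves tameness.

**Proposition 5.**

(a) *If a family $f$ in $J[u^{\pm1}]$ is tame over $R[u^{\pm1}]$, then $\psi_uf$ is tame over $Z[u^{\pm1}]$.*

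(b) *A family $f$ in $J[v^{\pm1}]$ is tame over $R[v^{\pm1}]$ if and only if $\psi_vf$ is tame over $Z$.*

*Proof.* (a) Throughout this part, $u^{\pm1}$ is adjoined to every ring and module, and we omit it from the notation. By Lemma 1(a), we may assume that $f$ takes values in a single $J_a$. Put $F=\psi_uf$. We prove by induction on $b\ge a$ that $F\bmod\mathcal H_{>b}$ is tame over $Z$. The case $b=\ell_0$ is the assertion.

Let $b=a$. By Lemma 1(a,b), $f$ is tame over $R[v^{\pm1}]$ as a family in $J_a[v^{\pm1}]$. By Lemma 4(a), it is tame over $Z$. Now apply the $Z$-linear map $\iota_a^{-1}$.

Let $b>a$, and assume that $F\bmod\mathcal H_{\ge b}$ is tame. Its image under $\bar\phi_b$ is a family in $K_b'$ that is tame over $Z$. By Lemma 4(a,b), this image is tame over $R$.

The values of $F$ are combinations of elements $C_x$ with $a(x)=a$, with coefficients independent of $v$. So (9) gives
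$$\phi_bF=\operatorname{rem}\,\bar\phi_b(F\bmod\mathcal H_{\ge b}).$$
Since $\operatorname{rem}$ is $R$-linear, $\phi_bF$ is tame over $R$. It is then tame over $R[v^{\pm1}]$ by Lemma 1(b), and over $Z$ by Lemma 4(a). The injection (8) and Lemma 1(a) complete the induction.

(b) Suppose $f$ is tame. Rename $v$ as $u$, apply (a), and then specialize $u$ to $v$. By Lemma 1(a,b), the result $\psi_vf$ is tame over $Z$.

Conversely, let $F$ be a tame family in $\mathcal H_{\ge b}$. We show that $\psi_v^{-1}F$ is tame by descending induction on $b$. The case $b>\ell_0$ is trivial. The family $f_b=\iota_b(F\bmod\mathcal H_{>b})$ is tame over $Z$, hence over $R[v^{\pm1}]$. By the direction just proved, $F-\psi_vf_b$ is tame. It takes values in $\mathcal H_{>b}$, so $\psi_v^{-1}F-f_b$ is tame by induction. Hence $\psi_v^{-1}F$ is tame. ∎

**Theorem 6.** *For $w,w'\in W_f$, the family $\lambda\mapsto C_{wt_\lambda w'}$ on $X_+$ is tame over $Z$.*

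*Proof.* Write $x_\lambda=wt_\lambda w'$. By Lemma 2 and Proposition 5(b), the family
$$\psi_v^{-1}H_{x_\lambda}=\sum_yg_{y,x_\lambda}\,j_y\ \in\ j_{x_\lambda}+vJ[v]$$
is tame over $R[v^{\pm1}]$. By Lemma 3, $\lambda\mapsto j_{x_\lambda}$ is tame over $R$. It is therefore tame over $R[v^{\pm1}]$ as a family in $J[v^{\pm1}]$. Apply Proposition 5(b) again. ∎

## 5. Proof of Theorem A

**Lemma 7.** *Let $L$ be a Laurent polynomial ring over $\mathbb Z$, and let $f$ be a tame family in $L$. Let $p$ be the monic generator of the annihilator of $f$ in $\operatorname{Frac}(L)[T_i]$. Then every nonzero root of $p$ has a positive power equal to a Laurent monomial of $L$.*

*Proof.* We may assume $f\ne0$. The polynomial $p$ divides a monic polynomial in $L[T_i]$, so $p\in L[T_i]$ by Gauss's lemma. Moreover, $L[T_i]/(p)\subset L\langle f\rangle$ is an integral extension. By tameness, at every point of the compact torus of $L$, all roots of $p$ have modulus at most $1$.

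Jensen's formula in the variable $T_i$ now shows that $\log|p|$ has mean zero on the compact torus of $L[T_i^{\pm1}]$. By (K), $p$ is $\pm$ a monomial times a product of cyclotomic polynomials evaluated at monomials $T_i^ky$, with $y$ a monomial of $L$. A nonzero root $\zeta$ of $p$ is a root of such a factor with $k\neq0$. So $\zeta^ky$ is a root of unity, which proves the claim. ∎

*Proof of Theorem A.* Let $f:X_+\to\Theta$ be a Bernstein coordinate of the family $C_{wt_\lambda w'}$. By Theorem 6 and Lemma 1(a,b), $f$ is tame over $\Theta$. Let $p$ be as in Lemma 7. Each nonzero root $\zeta$ of $p$ has a positive power of the form $v^k\theta_\nu$. We first show that $k=0$.

By (2), left or right multiplication by $H_s^{\pm1}$, for $s\in W_f$, changes $v$-degrees of Bernstein coordinates by at most $1$. By (3), the coordinates of all $H_y$ and all $H_y^{-1}$ therefore have degrees in $[-2\ell_0,2\ell_0]$. Self-duality gives
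$$C_x=\sum_yh_{y,x}(v)H_y=\sum_yh_{y,x}(v^{-1})H_{y^{-1}}^{-1}.$$
The first sum bounds the degrees from below, and the second from above. Thus $f$ takes values in the finite $\mathbb Z[X]$-module $\bigoplus_{|k|\le2\ell_0}v^k\mathbb Z[X]$.

Evaluation on a box shows that $\mathbb Z[X][T_1,\dots,T_r]f$ is finite over $\mathbb Z[X]$. So $p$ divides a monic polynomial with coefficients in $\mathbb Z[X]$. Hence $\zeta$ is algebraic over $\operatorname{Frac}\mathbb Z[X]$, which forces $k=0$.

There are finitely many choices of $w$, $w'$, the coordinate $f$, the index $i$ and the root $\zeta$. We can therefore choose one $m$, divisible by $|X/Q|$, such that:

* every nonzero root satisfies $\zeta^m=\theta_\nu$ for some $\nu\in Q$;
* $0$ has multiplicity at most $m$ as a root of every $p$.

Let $\Sigma$ be the union, with multiplicities, of the $W_f$-orbits of all these $\nu$. Each $p$ divides $T_i^m\prod_{\nu\in\Sigma}(T_i^m-\theta_\nu)$. This operator has central coefficients and kills every coordinate, so it kills the family $C_{wt_\lambda w'}$. That is the stated recurrence.

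A dominant alcove corresponds to an element $t_\lambda w'$ with $\lambda\in X_+$. Taking $w=1$ and applying $h\mapsto1\otimes h$ gives the second formula. ∎

## 6. Proof of Theorem B

Let $M$ be a free abelian group with a basis indexed by a definable set. Call a map $f$ from a definable set to $M$ *controlled* if the $q$-th coefficient of $f(p)$ is PQP in $(p,q)$ and vanishes for $|q|>c(1+|p|)$, for some constant $c$. By (S), a linear or bilinear map that is controlled on basis elements takes controlled maps to controlled maps.

We use three $\mathbb Z$-bases of $\mathcal H$:

* the Bernstein basis $v^k\theta_\lambda H_w$, with $w\in W_f$;
* the standard basis $v^kH_x$;
* the Kazhdan–Lusztig basis $v^kC_x$.

For $\mathcal H[u^{\pm1}]$ we multiply these by powers of $u$.

**Lemma 8.** *A tame family in $\mathcal H$ or $\mathcal H[u^{\pm1}]$ is controlled in the Bernstein basis.*

*Proof.* Each Bernstein coordinate $f$ is a tame family in $\Theta$ or $\Theta[u^{\pm1}]$. By Lemma 7, $f$ is killed by operators $T_i^m\prod_j(T_i^m-y_{ij})$, for some $m\geq 1$ and some monomials $y_{ij}$. Hence
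$$\sum_{\mathbf n}f(\mathbf n)\,\mathbf t^{\mathbf n}=\frac{\text{a polynomial in }\mathbf t}{\prod_{i,j}(1-y_{ij}t_i^m)}.$$
A coefficient of the inverse of the denominator counts nonnegative integer solutions of a linear system, so it is PQP by (S). The exponents occurring alongside $\mathbf t^{\mathbf n}$ are $O(1+|\mathbf n|)$. The numerator contributes a finite integer combination of shifts. ∎

**Lemma 9.** *The Bernstein basis is controlled in the standard basis.*

*Proof.* By (2), multiplication is controlled in the Bernstein basis. By (3), so is the map $y\mapsto H_{y^{-1}}$. We claim that $\tau:\mathcal H\to\mathbb Z[v^{\pm1}]$ is controlled on the Bernstein basis.

Granting this, the coefficient of $v^kH_y$ in $\theta_\lambda H_w$ is
$$[v^k]\,\tau(\theta_\lambda H_wH_{y^{-1}}),$$
which is PQP. The support bound holds because $\theta_\lambda H_w$ is a product of $O(1+|\lambda|)$ elements $H_s^{\pm1}$ and a basis element of length zero.

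To prove the claim we use intertwiners, following Opdam [O]. Put
$$E(h)=\sum_\lambda\tau(\theta_{-\lambda}h)\,\theta_\lambda .$$
Since $\tau$ is a trace, $E(\theta h)=E(h\theta)=\theta E(h)$ for $\theta\in\Theta$.

For $w\in W_f$, the series $E(H_w)$ is supported in $\mathbb N\Phi^+$. Indeed, choose $\mu$ with $\mu$ and $\mu-\lambda$ dominant. Then
$$\tau(\theta_{-\lambda}H_w)=\tau\big(H_{t_\mu}^{-1}H_wH_{t_{\mu-\lambda}}\big).$$
If this is nonzero, some element of $W_ft_{\mu-\lambda}$ is $\le t_\mu$ in the Bruhat order. This implies $\mu-\lambda\le\mu$ in the dominance order.

So $E$ takes values in the ring of series supported in finitely many translates of $\mathbb N\Phi^+$. This ring is an integral domain, and $1-\theta_\beta$ is a unit in it for every root $\beta$.

For a simple root $\alpha$ and $s=s_\alpha$, put $Y_s=(1-\theta_{-\alpha})H_s-\xi$. By (2), $Y_s\theta_\lambda=\theta_{s\lambda}Y_s$. Let $Y_w$ be the product of the $Y_s$ along a reduced word for $w$. Then $(\theta_\lambda-\theta_{w\lambda})E(Y_w)=0$ for all $\lambda$, so $E(Y_w)=0$ for $w\neq1$. Also,
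$$Y_w\in\prod_\beta(1-\theta_\beta)\,H_w+\sum_{w'<w}\Theta H_{w'},$$
where $\beta$ runs over a set of roots.

By induction on $\ell(w)$, starting from (4), each $E(H_w)$ is an element of $\Theta$ divided by a product of factors $1-v^k\theta_\alpha$ with $\alpha>0$. Its coefficients are PQP by (S). The powers of $v$ occurring alongside $\theta_\lambda$ are $O(1+|\lambda|)$. This proves the claim. ∎

**Proposition 10.** *A tame family in $\mathcal H$ is controlled in the standard basis and in the Kazhdan–Lusztig basis.*

*Proof.* Lemmas 8 and 9 give the first statement, for $\mathcal H[u^{\pm1}]$ as well as for $\mathcal H$.

For the second, write $f(\mathbf n)=\sum_yc_y(\mathbf n;v)C_y$. By Proposition 5(b), the family $\sum_yc_y(\mathbf n;u)j_y$ is tame over $R[u^{\pm1}]$. By Proposition 5(a), the family
$$\sum_yc_y(\mathbf n;u)\,C_y\in\mathcal H[u^{\pm1}]$$
is tame, so it is controlled in the standard basis. Since $h_{y,x}\in\delta_{y,x}+v\mathbb Z[v]$, its coefficient at $u^kv^0H_y$ is exactly $[u^k]c_y(\mathbf n;u)$. ∎

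*Proof of Theorem B.* The group $W$ is covered by the images of finitely many injective definable maps $\lambda\mapsto x_\lambda=wt_\lambda w'$ from $X_+$. It suffices to work on each image.

The families $C_{x_\lambda}$ and $H_{x_\lambda}$ are tame by Theorem 6 and Lemma 2. Proposition 10 gives the statements for $h_{y,x}$ and $g_{y,x}$. Formula (1) gives the statement for $n_{y,x}$.

If $f$ and $f'$ are tame in $\mathcal H$, so is $F(\lambda,\lambda')=f(\lambda)f'(\lambda')$, because $Z\langle F\rangle$ is a quotient of $Z\langle f\rangle\otimes_ZZ\langle f'\rangle$. Applying Proposition 10 to products of two Kazhdan–Lusztig families gives the statement for $h_{x,y,z}$.

The values at $v=1$ are obtained by summing over $k$, using (S) and the support bounds. ∎

## 7. Proof of Corollary C

**Part 1.** The alcove $x(\mu)$ is determined by the $\ell_0$ integers $\lfloor\langle\mu+\rho,\alpha^\vee\rangle/l\rfloor$ with $\alpha>0$. It is a definable function of these integers, and that function does not depend on $l$. The orbit condition in the definition of $n_{\lambda\mu}$ is the equality
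$$x(\lambda)^{-1}(\lambda+\rho)=x(\mu)^{-1}(\mu+\rho).$$
After testing it, we evaluate one fixed PQP function from Theorem B. All this takes a bounded number of additions, subtractions, multiplications, integer divisions and comparisons. The integers involved have binary length linear in that of the input.

To find the formula from $\Phi$, enumerate the finite descriptions of PQP functions $p(y,x,k)$ on $W_{\rm aff}^2\times\mathbb Z$ supported on $\ell(y)\le\ell(x)$ and $0\le k\le\ell(x)$. For each, put $C'_x=\sum_{y,k}p(y,x,k)v^kH_y$. Test whether $C_1'=1$ and whether
$$C'_xC_s=C'_{xs}+\sum_{z:\ zs<z}p(z,x,1)\,C'_z\qquad\text{whenever }xs>x .$$

By §2.4, this amounts to the vanishing of finitely many effectively computable PQP functions. Such vanishing is decidable: cover each piece by sets $a+\sum_i\mathbb Nb_i$, and check whether the resulting polynomials are zero.

The displayed identity is the Kazhdan–Lusztig recursion, and it determines $C'_x$ by induction on length. So a candidate passes exactly when $C'_x=C_x$ for all $x$. By Theorem B, some candidate passes. Formula (1) and (S) then give the required formulas for $n_{y,x}$.

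**Part 2.** By Theorem B and (S), the function $x\mapsto\sum_{\ell(y)\le\ell(x)}h_{y,x}(1)$ is PQP. Every PQP function has polynomial growth.

**Part 3.** For fixed $l$, the map $\mu\mapsto x(\mu)$ and the orbit condition are definable, and $1+\ell(x(\mu))$ is comparable with $1+|\mu|$. So $\mu\mapsto\operatorname{ch}\mathsf T(\mu)$ is controlled in the basis of Weyl characters. Weyl's dimension formula and (S) give the statement about dimensions.

The inverse change of basis is also controlled. Let $\mathcal A(\lambda)\subset W^f$ be the set of alcoves whose closure contains $\lambda+\rho$. By [GW, §2.1], at $v=1$ we have
$$\underline N_{x(\mu)}=\sum_\lambda n_{\lambda\mu}(1)\sum_{y\in\mathcal A(\lambda)}N_y .$$
On the other hand, $N_y=\sum_{x\in W^f}g_{x,y}\underline N_x$. Hence the coefficient of $\operatorname{ch}\mathsf T(\mu)$ in $\operatorname{ch}\Delta(\lambda)$ is
$$\sum_{y\in\mathcal A(\lambda)}g_{x(\mu),y}(1)$$
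if the orbit condition holds, and is zero otherwise. This is PQP by Theorem B. It vanishes unless $\ell(x(\mu))\le\ell(x(\lambda))$.

Finally, multiplication of Weyl characters is controlled. Steinberg's formula writes its structure constants as signed sums of values of Kostant's partition function, which is PQP by (S). The support bound comes from the dominance order.

Expand $\operatorname{ch}\mathsf T(\lambda)$ and $\operatorname{ch}\mathsf T(\mu)$ in Weyl characters, multiply, and convert back. Each step is controlled, so the product is controlled in the basis of tilting characters. Its coefficients are the required multiplicities. ∎
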